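\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\sfp}{\mathsf p}
\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\Airy}{\mathrm{Airy}_\beta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
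\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arccot}{arccot}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{A Short Proof that Loop Equations Characterize\\
$\Sine$ and $\Airy$ for All $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bourgade and Huang proved that, when $\beta>0$ is rational, the bulk and edge
loop equations have no solutions other than $\Sine$ and $\Airy$. We give a short
proof of this theorem. It applies to every $\beta>0$, as they conjectured.

We show that any solution is an infinite log-gas with small counting
fluctuations. Uniqueness then follows from the Pr\'ekopa--Leindler inequality in
the bulk, and from the Holley--Preston inequality at the edge.
\end{abstract}

\setcounter{tocdepth}{2}
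\tableofcontents

\section{Introduction}

The eigenvalues of many large random matrices, seen at the scale of their
spacing, converge to one of two point processes: $\Sine$ inside the spectrum
\cite{VV}, and $\Airy$ at a soft edge \cite{RRV}. Such \emph{universality}
statements are traditionally proved either from exact formulas or by comparison
with a Gaussian model; see \cite{EY}.

Bourgade and Huang \cite{BH} recently proposed a third method. Integration by
parts in a $\beta$-ensemble gives identities between moments of the Stieltjes
transform, the \emph{loop equations} \cite{Joh}. They proved that for rational
$\beta$ the microscopic limits of these identities determine the limiting
process. Universality for a given model is thus reduced to checking approximate
loop equations; see \cite{HHW} for an application to random regular graphs.
Their proof turns the hierarchy into deformed Calogero--Moser--Sutherland systems
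for averaged ratios of characteristic polynomials. It computes the holonomic rank
of these systems, constructs a basis of solutions with prescribed asymptotics,
and finds the coefficients of the observable in that basis. The ratios can be
balanced only when $\beta$ is rational.

In this paper we replace that analysis with two elementary properties of the
logarithmic interaction: on ordered configurations, $\prod_{i<j}|x_i-x_j|^\beta$
is log-concave and log-supermodular. The first gives uniqueness in the bulk and
the second at the edge. Neither depends on the arithmetic of $\beta$.

\subsection{Main results}

Fix $\beta>0$. We normalize $\Sine$ to have intensity $1/\pi$, and orient $\Airy$
so that its points tend to $-\infty$. A \emph{Nevanlinna function} is a
holomorphic map $s:\bC_+\to\bC_+\cup\bR$. It has a unique representation
\begin{equation}\label{e:nev}
s(w)=b+cw+\int_\bR\Big(\frac1{x-w}-\frac{x}{1+x^2}\Big)\rd\mu(x),
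\qquad b\in\bR,\quad c\ge0,\quad \int_\bR\frac{\rd\mu(x)}{1+x^2}<\infty,
\end{equation}
with $\mu\ge0$, and we set $s(\bar w)=\overline{s(w)}$. Following \cite{BH}, we
call $s$ \emph{particle-generated} if $\mu$ is a locally finite sum of unit point
masses, with repetitions allowed. To treat the two regimes together, put
\[
\kappa:=\frac{2-\beta}{\beta},\qquad
W(w):=\begin{cases}-1&\text{in the bulk},\\ w&\text{at the edge}.\end{cases}
\]

\begin{assumption}[Loop equations]\label{a:loop}
The random Nevanlinna function $s$ is particle-generated, and each $s(w)$,
$w\notin\bR$, has finite moments of all orders. For all $p\ge1$ and
$w_1,\dots,w_p\in\bC\setminus\bR$,
\begin{equation}\label{e:loop}
\bE\Big[\big(\kappa s'(w_1)+s(w_1)^2-W(w_1)\big)\prod_{j=2}^p s(w_j)\Big]
+\frac2\beta\,\bE\Big[\sum_{j=2}^p\partial_{w_j}
\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{\ell\ne1,j}s(w_\ell)\Big]=0,
\end{equation}
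with difference quotients extended holomorphically to the diagonal.
\end{assumption}

\begin{theorem}\label{t:bulk}
For every $\beta>0$, if $s$ satisfies Assumption~\ref{a:loop} with $W(w)=-1$,
then $\mu$ has the law of $\Sine$.
\end{theorem}

\begin{theorem}\label{t:edge}
For every $\beta>0$, if $s$ satisfies Assumption~\ref{a:loop} with $W(w)=w$,
then $\mu$ has the law of $\Airy$.
\end{theorem}

For rational $\beta$ these are \cite[Theorems 1.5 and 1.11]{BH}, and for general
$\beta$ they are \cite[Conjecture 1.13]{BH}. The convergence criteria of
\cite{BH} therefore also extend to all $\beta$.

\begin{corollary}\label{c:conv}
Let $\beta>0$, and let $s_N$ be random particle-generated Nevanlinna functions
with measures $\mu_N$. Let $\Omega_N$ be events with $\bP(\Omega_N)\to1$, such
that $\mathbf 1_{\Omega_N}s_N(w)$ has all moments. Suppose that for all $p$ and
$w_1,\dots,w_p\notin\bR$, the left side of \eqref{e:loop}, written for $s_N$ and
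with both expectations restricted to $\Omega_N$, is
\[
\oo(1)\Big(1+\bE\big[\mathbf 1_{\Omega_N}\max_j|s_N(w_j)|^{p+1}\big]\Big).
\]
Then $\mu_N$ converges in law, for the vague topology, to $\Sine$ in the bulk
case and to $\Airy$ in the edge case.
\end{corollary}

There is a parallel line of work on $\Sine$ as a Gibbs measure. It satisfies the
Dobrushin--Lanford--Ruelle (DLR) equations \cite{DHLM}, and it is the only
minimizer of a free energy, by strict convexity in the gaps \cite{EHL}. Assiotis
\cite{As} proved that it is the only stationary DLR solution of finite energy,
through a subextensive entropy comparison with the circular ensemble and a
transport inequality. He also asked for a rigorous link between the DLR and loop
equations. Chabredier and Lebl\'e \cite{CL} proved stationarity and uniqueness of
DLR solutions under a bound on the number variance, through a variational
principle and \cite{EHL}. These papers, which concern the bulk, are the closest
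to ours. Our bulk argument shares their basic mechanism, that a boundary effect
of size $\oo(n)$ cannot compete with strict convexity in $n$ gaps. It needs no
reference ensemble, entropy or renormalized energy.

We use no result from \cite{BH} or from the four papers just mentioned. Besides
basic analysis and ergodic theory, the inputs are the Palm inversion formula and
the two inequalities named in the abstract, all stated below. The convergence
theorems of \cite{VV,RRV} serve only to give the unique solutions their names.

\subsection{Proof ideas}

\noindent\emph{Step 1: the loop equations control the counting function.}
The moment method of Bourgade, Mody and Pain \cite{BMP}, also used in
\cite{BH,BSZ}, shows that $s^2$ is close to $W$. We only need a crude
consequence: the number of particles between $0$ and $E$ is known up to
$\OO(|E|^{1/4})$.

\step{Step 2: the loop equations imply the Gibbs property.}
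The hierarchy is an integration by parts formula for the vector fields
$1/(x-w)$. Superposing them gives the formula for all compactly supported vector
fields, and this identifies the conditional law in an interval. The principle is
classical for short-range interactions \cite{AKR}; see also
\cite[Appendix F]{BH} for the relation with the BBGKY hierarchy.

\step{Step 3: in the bulk, every solution is ergodic.}
Sending $w_1\to\ri\infty$ shows that every solution is stationary, a statement of
Mermin--Wagner type (compare \cite{FP,CL}). Changing the exterior changes the
conditional density of $n$ typical particles by a factor $e^{\oo(n)}$, whereas
averages of gap observables concentrate at speed $n$. For the latter we apply the
Pr\'ekopa--Leindler inequality in the manner of Maurey \cite{Mau}. So every
solution is ergodic. As a mixture of solutions is a solution, there is only one.

\step{Step 4: at the edge, any two solutions dominate each other.}
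By Step 1, the $j$-th particles of two solutions satisfy $x_j-y_j\to0$. Hence
$x_j\le y_j+\eps$ for large $j$, and log-supermodularity carries this order to
the first particles. Log-supermodularity of $\beta$-ensembles appears in
\cite{BKM}, and comparison with slightly shifted copies is used for line
ensembles in \cite{AH,HZ}.

\subsection*{Outline of the paper.}
Section~\ref{s:loop} shows that $\Sine$ and $\Airy$ are solutions and proves the
counting estimate. Section~\ref{s:gibbs} proves the Gibbs property.
Section~\ref{s:unique} proves Theorems~\ref{t:bulk} and \ref{t:edge}.

\subsection*{Notation.}
We write $\|X\|_q=\bE[|X|^q]^{1/q}$ and $\mu(\varphi)=\int\varphi\,\rd\mu$.
Constants $C$ are deterministic and may depend on $\beta$ and on fixed test
functions or bounded sets. In almost sure statements, the constant in
$\OO(\cdot)$ may be random. Let $m$ be the Nevanlinna function with $m^2=W$, and
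$\rho$ its measure:
\[
m(w)=\ri,\quad\rd\rho=\frac{\rd x}{\pi}\quad\text{(bulk)};\qquad
m(w)=\sqrt w,\quad\rd\rho=\mathbf 1_{x<0}\frac{\sqrt{|x|}\,\rd x}{\pi}
\quad\text{(edge)}.
\]

\section{Bulk and edge loop equations}\label{s:loop}

\subsection{Properties of Nevanlinna functions}

For a Nevanlinna function $s$ and $w,z\notin\bR$, set
\[
S:=1+|s(\ri)|,\qquad T(w):=\kappa s'(w)+s(w)^2-W(w),
\]
\[
D_ws(z):=-\partial_z\frac{s(w)-s(z)}{w-z}=-\int\frac{\rd\mu(x)}{(x-w)(x-z)^2}.
\]
Thus $D_w$ is the derivative when each particle $x$ moves with velocity
$1/(x-w)$. Extend it by the Leibniz rule to polynomials $F$ in finitely many
values $s(z_j)$. Then \eqref{e:loop} reads
\begin{equation}\label{e:TD}
\bE[T(w)F]=\frac2\beta\,\bE[D_wF].
\end{equation}
Since $\Im s(z)/\Im z=c+\int|x-z|^{-2}\rd\mu(x)$, we have
\begin{equation}\label{e:ward}
|s'(z)|\le\frac{\Im s(z)}{\Im z},\qquad
|D_ws(z)|\le\frac1{|\Im w|}\frac{\Im s(z)}{\Im z}.
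\end{equation}
In \eqref{e:nev} we have $b=\Re s(\ri)$ and $c+\int(1+x^2)^{-1}\rd\mu=\Im s(\ri)$,
and the integrand equals $(1+x^2)^{-1}\big(w+\frac{1+w^2}{x-w}\big)$. Hence, for
$w$ and $I$ in a fixed bounded set,
\begin{equation}\label{e:S}
|s(w)|\le\frac{CS}{|\Im w|},\qquad \mu(I)\le CS.
\end{equation}

We will use the Helffer--Sj\"ostrand formula. Fix $\chi\in C_c^\infty(\bR)$ equal
to $1$ near $0$. For $v\in C_c^\infty(\bR)$, let
\[
\tilde v(x+\ri y):=\chi(y)\Big(v(x)+\ri yv'(x)-\frac{y^2}2v''(x)\Big),\qquad
\langle v,g\rangle:=\frac1\pi\int_\bC\partial_{\bar w}\tilde v(w)\,g(w)\,\rd^2w.
\]
Then $\partial_{\bar w}\tilde v=\OO(y^2)$. By the Cauchy--Pompeiu formula,
$\langle v,g\rangle=0$ if $g$ is holomorphic near $\supp\tilde v$, and for real
$x$ and particle-generated $s$,
\begin{equation}\label{e:HS}
\Big\langle v,\frac1{x-\cdot}\Big\rangle=v(x),\qquad
\Big\langle v,\frac1{(x-\cdot)^2}\Big\rangle=-v'(x),\qquad
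\langle v,s\rangle=\mu(v).
\end{equation}

To count particles we use a form of Pleijel's inequality \cite{Ple}.

\begin{lemma}\label{l:pleijel}
Let $s$ be any Nevanlinna function, and $w_k=E_k+\ri\eta_k\in\bC_+$ with
$E_1\le E_2$. Then
\[
\Big|\pi\mu((E_1,E_2])-\Im\int_{w_1}^{w_2}s(w)\,\rd w\Big|
\le C\big(\eta_1|s(w_1)|+\eta_2|s(w_2)|\big).
\]
\end{lemma}

\begin{proof}
The functional
$g\mapsto\Im\int_{w_1}^{w_2}g-\eta_2\Re g(w_2)+\eta_1\Re g(w_1)$
vanishes on affine functions with real coefficients. On $g(w)=1/(x-w)$ it equals
$\vartheta(t_2)-\vartheta(t_1)$, where $t_k=(x-E_k)/\eta_k$ and
$\vartheta(t)=\arccot t-t/(1+t^2)$, with $\arccot t\in(0,\pi)$. Now
$|\vartheta(t)-\pi\mathbf 1_{t\le0}|\le C/(1+t^2)$, and
$\int(1+t_k^2)^{-1}\rd\mu(x)\le\eta_k\Im s(w_k)$. Integrate against $\mu$.
\end{proof}

\subsection{$\Sine$ and $\Airy$ are solutions}

The compactness argument in this subsection follows \cite[Section 2]{BH}.

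\begin{lemma}\label{l:compact}
Under the hypotheses of Corollary~\ref{c:conv}, every subsequence has a further
subsequence along which $\mu_N$ converges in law to the measure of a function
satisfying Assumption~\ref{a:loop}.
\end{lemma}

\begin{proof}
After conditioning on $\Omega_N$, we may assume $\bP(\Omega_N)=1$. Take $w=\ri$
and $F=s_N(\ri)^{q-2}s_N(-\ri)^q$, $q\ge2$, in the approximate form of
\eqref{e:TD}. By \eqref{e:ward},
\[
\bE|s_N(\ri)|^{2q}\le C_q\,\bE(1+|s_N(\ri)|)^{2q-1}
+\oo(1)\big(1+\bE|s_N(\ri)|^{2q}\big).
\]
So $s_N(\ri)$ is bounded in every $L^q$. By \eqref{e:S} and Montel's theorem,
$s_N$ is tight for locally uniform convergence. By \eqref{e:S} and \eqref{e:HS},
such convergence implies vague convergence of the measures, and vague limits of
integer-valued measures are integer-valued. Finally, each term in \eqref{e:loop}
is a continuous function of $s$ bounded by a power of $S$, so the equations pass
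to the limit by uniform integrability.
\end{proof}

\begin{proposition}\label{p:exist}
The processes $\Sine$ and $\Airy$ are the measures of functions satisfying
Assumption~\ref{a:loop}, in the bulk and edge cases respectively.
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_N$ have density proportional to
$\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta(ax_i+bx_i^2/2)}$, with
\[
(a,b)=\Big(0,\frac1{2N}\Big)\quad\text{(bulk)},\qquad
(a,b)=\Big(N^{1/3},\frac1{2N^{1/3}}\Big)\quad\text{(edge)}.
\]
These are the two scalings of the Gaussian $\beta$-ensemble, and
$\sum_i\delta_{x_i}$ converges in law to $\Sine$ \cite[Theorem 1]{VV} and to
$\Airy$ \cite[Theorem 1.1]{RRV}, respectively. Let $g(w)=\sum_i(x_i-w)^{-1}$ and
$s_N(w)=g(w)+a+bw$. Integration by parts in each $x_i$ gives
\[
\frac2\beta\bE[D_wF]=\bE\big[\big(\kappa g'(w)+g(w)^2+2(a+bw)g(w)+2bN\big)F\big].
\]
This is \eqref{e:TD} for $s_N$, with $W$ replaced by
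$W_N(w)=(a+bw)^2-2bN+\kappa b$. In both cases $W_N\to W$, so
Lemma~\ref{l:compact} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conv}]
By Theorems~\ref{t:bulk} and \ref{t:edge}, all the limits in
Lemma~\ref{l:compact} have the required law.
\end{proof}

\subsection{Local law}

Let $h$ be the right-continuous function with $h(0)=0$ and
$\rd h=\rd\mu-\rd\rho$.

\begin{proposition}\label{p:local}
Under Assumption~\ref{a:loop}, the following statements hold.
\begin{enumerate}
\item[\textup{(i)}] $\bE e^{\lambda S}<\infty$ for all $\lambda$. In the bulk,
$\|T(\ri y)\|_2\le C/y$ for $y\ge1$.
\item[\textup{(ii)}] Almost surely $h(E)=\OO((1+|E|)^{1/4})$ on $\bR$. At the
edge, $\mu((0,\infty))<\infty$ almost surely.
\item[\textup{(iii)}] Almost surely $c=0$ in \eqref{e:nev}, and for $w\in\bC_+$,
\begin{equation}\label{e:rep}
s(w)=m(w)+\lim_{R\to\infty}\int_{(-R,R]}\frac{\rd h(x)}{x-w}.
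\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Moments.}
Let $w=E+\ri\eta\in\bC_+$, $P=s(w)^2-W(w)$ and $d=\dist(W(w),[0,\infty))$. Every
$\zeta$ with $\Im\zeta\ge0$ satisfies
$|\zeta|\Im\zeta\le\dist(\zeta^2,[0,\infty))$, since this distance is
$2|\Re\zeta|\Im\zeta$ when $|\Re\zeta|\ge\Im\zeta$ and $|\zeta|^2$ otherwise.
Therefore
\begin{equation}\label{e:Z}
Z:=\eta^{-2}|s(w)|\Im s(w)\le\eta^{-2}(|P|+d).
\end{equation}
Take $F=P^{q-1}\bar P^q$ in \eqref{e:TD}. By \eqref{e:ward},
\[
\bE|P|^{2q}\le|\kappa|\,\bE\big[Z^{1/2}|P|^{2q-1}\big]
+\frac{8q}\beta\,\bE\big[Z|P|^{2q-2}\big].
\]
H\"older's inequality gives
$\|P\|_{2q}^2\le Cq\|Z\|_q\le Cq\eta^{-2}(\|P\|_{2q}+d)$, and so
\begin{equation}\label{e:P}
\|P\|_{2q}\le C\Big(\frac q{\eta^2}+\frac{\sqrt{qd}}\eta\Big).
\end{equation}
At $w=\ri$ this yields $\|S\|_{4q}\le C\sqrt q$, which is the first claim in (i).
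The second follows from \eqref{e:P} and $|s'(\ri y)|\le(1+|P|)^{1/2}/y$.

\step{Step 2. Positive particles at the edge.}
Take $w=k+\ri$ with $k\ge1$, so that $d=1$ and $\|P\|_4\le C$. If $[k,k+1]$
contains a particle, then $\Im s(w)\ge1/2$. By \eqref{e:Z} this forces
$|s(w)|\le2(|P|+1)$, whence $k\le|s(w)|^2+|P|\le5(|P|+1)^2$. This has probability
at most $C/k^2$, and the Borel--Cantelli lemma gives $\mu((0,\infty))<\infty$.

\step{Step 3. Counting.}
Suppose $\eta|m(w)|\ge1$, and at the edge suppose also $\Re w\le0$. Then
$|s+m|\ge\Im m\ge|m|/\sqrt2$ and $d\le|m|^2$. Since $s-m=P/(s+m)$, \eqref{e:P}
gives
\begin{equation}\label{e:local}
\|s(w)-m(w)\|_q\le C_q/\eta.
\end{equation}
Let $|E|\ge1$, with $E<0$ at the edge. The bound \eqref{e:local} holds along the
polygonal path
\[
\ri\ \to\ \ri|E|\ \to\ E+\ri|E|\ \to\ E+\ri|W(E)|^{-1/2},
\]
on which $\int|\rd w|/\Im w\le C\log(2+|E|)$. At its two ends $\eta|m|\le2$, so
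$\|\eta s\|_q\le C_q$ there. Applying Lemma~\ref{l:pleijel} to $s$ and to $m$ and
subtracting, we get
\[
\|h(E)\|_q\le C_q\log(2+|E|).
\]
Markov's inequality with $q=16$ and the Borel--Cantelli lemma give
$h(E)=\OO(|E|^{1/4})$ along $E=\pm\sqrt k$, $k\ge1$ (only $-\sqrt k$ at the
edge). The $\rho$-mass between consecutive such points is bounded and $\mu\ge0$,
so the bound extends to the points in between. With Step 2 this proves (ii).

\step{Step 4. Representation.}
By (ii) and integration by parts, the limit in \eqref{e:rep} exists and equals
$J(w)=\int h(x)(x-w)^{-2}\rd x$, and $J(\ri y)\to0$ as $y\to\infty$. Subtracting
the representations \eqref{e:nev} of $s$ and $m$ shows that $s-m-J=b'+cw$ for a
random constant $b'$. By \eqref{e:local}, $s(\ri y)-m(\ri y)\to0$ in probability.
Hence $b'=c=0$.
\end{proof}

\section{The Gibbs property}\label{s:gibbs}

We now identify the conditional law of finitely many particles given the others.
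For particles $x_1,\dots,x_n$ of $\mu$, define the potential $V$ of the remaining
ones, up to an additive constant, by
\begin{equation}\label{e:V}
V'(w):=s(w)-\sum_{i=1}^n\frac1{x_i-w}.
\end{equation}
By Proposition~\ref{p:local}(iii), $V'$ is a function of the remaining particles
alone. On a real interval free of them, $V'$ is real analytic and
$V''(t)=\sum(x-t)^{-2}\ge0$, the sum being over those particles. Put
\begin{equation}\label{e:density}
\sfp_V(x_1,\dots,x_n):=\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^ne^{-\beta V(x_i)}.
\end{equation}

\begin{proposition}\label{p:gibbs}
Under Assumption~\ref{a:loop}, $\mu$ almost surely has no multiple points. Let
$I$ be a bounded open interval, and let $\cF_I$ be generated by $\mu(I)$ and
$\mu|_{\bR\setminus I}$. Given $\cF_I$, the particles $x_1<\dots<x_n$ in $I$ have
density proportional to $\sfp_V$.
\end{proposition}

\begin{proof}
\emph{Step 1. Integration by parts.}
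List the particles in $I$ with multiplicity. For real $v\in C_c^\infty(I)$, set
\[
A_v:=\sum_iv'(x_i)+\beta\sum_{i<j}\frac{v(x_i)-v(x_j)}{x_i-x_j}
-\beta\sum_iv(x_i)V'(x_i),
\]
where the quotient means $v'(x_i)$ if $x_i=x_j$. As for \eqref{e:S}, we have
$n\le CS$ and $|V'|\le CS$ on any compact subset of $I$. Thus $|A_v|\le CS^2$. By
\eqref{e:V}, up to a function holomorphic on $I\cup(\bC\setminus\bR)$, $T(w)$
equals
\[
\frac2\beta\sum_i\frac1{(x_i-w)^2}+2\sum_{i<j}\frac1{(x_i-w)(x_j-w)}
+2\sum_i\frac{V'(x_i)}{x_i-w}.
\]
So $\langle v,T\rangle=-\frac2\beta A_v$ by \eqref{e:HS}. Let
$\varphi\in C_c^\infty(\bR)$ be real. In \eqref{e:TD} with
$F=s(z_1)\cdots s(z_k)$, pair the variable $w$ with $v$ and each $z_j$ with
$\varphi$. Fubini's theorem applies, because by \eqref{e:ward} and \eqref{e:S} the
integrands are bounded by $CS^{k+2}|\Im w|^{-2}\prod_j|\Im z_j|^{-2}$. The pairing
sends $D_ws(z)$ to $\mu(v\varphi')$, so
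\begin{equation}\label{e:poly}
\bE\big[\mu(\varphi)^kA_v+k\,\mu(\varphi)^{k-1}\mu(v\varphi')\big]=0,\qquad k\ge0.
\end{equation}
Proposition~\ref{p:local}(i) lets us sum the exponential series:
\begin{equation}\label{e:exp}
\bE\big[e^{\ri\mu(\varphi)}\big(A_v+\ri\mu(v\varphi')\big)\big]=0.
\end{equation}

\step{Step 2. No multiple points.}
Fix a real $\psi\in C_c^\infty(\bR)$ with $\int(\psi')^2=1$, and a nonnegative
$\omega\in C_c(I)$. Apply \eqref{e:poly} with $k=1$,
$v=\psi((\cdot-a)/\eps)$ and $\varphi=\psi'((\cdot-a)/\eps)$, and integrate
against $\omega(a)\rd a$. The variable inside the expectation is then at most
$CS^3$ in modulus for all small $\eps$, because $|A_v|\le CS^2/\eps$,
$\int|\mu(\varphi)|\omega\,\rd a\le CS\eps$ and
$\int|\mu(v\varphi')|\omega\,\rd a\le CS$.

Fix the configuration and let $\eps\to0$. Only values of $a$ within $\OO(\eps)$
of an atom contribute. Near an atom $x$ of multiplicity $r$, with $t=(x-a)/\eps$,
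\[
\mu(\varphi)=r\psi'(t),\qquad
A_v=\Big(r+\beta\frac{r(r-1)}2\Big)\frac{\psi'(t)}\eps+\OO(1),\qquad
\mu(v\varphi')=\frac{r\psi(t)\psi''(t)}\eps.
\]
Since $\int\psi\psi''=-1$, this atom contributes $\omega(x)\,r(r-1)(1+\beta r/2)$
in the limit. By dominated convergence, the sum of these nonnegative terms has
mean zero. As $\omega$ and $I$ are arbitrary, every atom has $r=1$.

\step{Step 3. Conditioning.}
By dominated convergence, \eqref{e:exp} extends to
$\varphi=\varphi_0\mathbf 1_I+\varphi_1\mathbf 1_{\bR\setminus I}$ with real
$\varphi_0,\varphi_1\in C_c^\infty(\bR)$. Indeed, use
$\chi_j\varphi_0+(1-\chi_j)\varphi_1$, where $\chi_j\in C_c^\infty(I)$ equals $1$
near $\supp v$ and increases to $\mathbf 1_I$. Fix $n\ge1$ and choose
$\varphi_0(x)=\lambda_0+\lambda_1x+\dots+\lambda_nx^n$ on $I$. Then
\[
e^{\ri\mu(\varphi)}
=e^{\ri\lambda_0\mu(I)+\ri\mu(\varphi_1\mathbf 1_{\bR\setminus I})}\,
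e^{\ri\lambda\cdot\sigma(x)},\qquad
\sigma(x):=\Big(\sum_ix_i,\dots,\sum_ix_i^n\Big).
\]
As $\lambda_0$ and $\varphi_1$ vary, the first factors form a multiplicative
class generating $\cF_I$. Therefore, on $\{\mu(I)=n\}$,
\begin{equation}\label{e:cond}
\bE\Big[\sum_iv(x_i)\partial_ig(x)+g(x)A_v\,\Big|\,\cF_I\Big]=0
\end{equation}
for $g=e^{\ri\lambda\cdot\sigma}$, and by Fourier inversion for $g=f\circ\sigma$
with $f\in C_c^\infty(\bR^n)$. The map $\sigma$ is a diffeomorphism from the
chamber $\{x\in I^n:x_1<\dots<x_n\}$ onto an open set, so this covers every test
function $g$ on the chamber. By separability, the null set in \eqref{e:cond} can
be taken independent of $g$ and $v$.

Let $\nu$ be the conditional law of $x$. By Step 2 it is carried by the chamber.
Take $g$ supported in a small box $J_1\times\dots\times J_n$ in the chamber, and
$v$ equal to $1$ on $J_k$ and to $0$ on the other sides. On this box
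$A_v=\partial_k\log\sfp_V$, and \eqref{e:cond} becomes
$\int\partial_k(g\sfp_V)\,\sfp_V^{-1}\rd\nu=0$. So the distribution
$\sfp_V^{-1}\nu$ has zero gradient. The chamber is connected, hence this
distribution is constant.
\end{proof}

By Propositions~\ref{p:local}(ii) and \ref{p:gibbs}, we may label the particles as
\[
\cdots<x_0\le0<x_1<x_2<\cdots\quad\text{(bulk)},\qquad
x_1>x_2>\cdots\quad\text{(edge)}.
\]
Let $\cG_n$ be generated by the $x_j$ with $j\notin\{1,\dots,n\}$, and let $V_n$
be the potential \eqref{e:V} of these particles.

\begin{corollary}\label{c:gibbs}
Given $\cG_n$, the vector $(x_1,\dots,x_n)$ has density proportional to
$\sfp_{V_n}$, on $\{0<x_1<\dots<x_n<x_{n+1}\}$ in the bulk and on
$\{x_1>\dots>x_n>x_{n+1}\}$ at the edge.
\end{corollary}

\begin{proof}
In the bulk, apply Proposition~\ref{p:gibbs} to $I=(0,R)$ on the event
$\{\mu(I)>n\}$, and condition further on the particles of $I$ other than
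$x_1,\dots,x_n$. This proves the claim on $\{x_{n+1}<R\}$. At the edge, do the
same with $I=(-R,R)$ on the event $\{\mu(I)>n,\ \mu([R,\infty))=0\}\in\cF_I$.
This shows that on $\{x_{n+1}>-R\}$, the conditional law restricted to
$\{x_1<R\}$ is a multiple of $\sfp_{V_n}$. In both cases let $R\to\infty$.
\end{proof}

\section{Unique characterization}\label{s:unique}

In view of Proposition~\ref{p:exist}, it remains to show that
Assumption~\ref{a:loop} determines the law of $\mu$.

\subsection{Proof of Theorem~\ref{t:bulk}}

Throughout this subsection and the next, $s$ satisfies Assumption~\ref{a:loop}
with $W=-1$.

\begin{lemma}\label{l:stat}
The process $\mu$ is stationary, with intensity $1/\pi$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:local}(i), $Y_y:=\ri yT(\ri y)$ converges weakly in $L^2$
to some $Y$ along a sequence $y\to\infty$. Since $|\ri y/(x-\ri y)|\le1$ and
$c=0$, we have $\ri yD_{\ri y}s(z)\to s'(z)$, with a bound $C_zS$. Hence
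\eqref{e:TD} gives
\begin{equation}\label{e:Y}
\bE\big[Ys(z_1)\cdots s(z_k)\big]
=\frac2\beta\sum_{j=1}^k\partial_{z_j}\bE\big[s(z_1)\cdots s(z_k)\big],
\qquad k\ge0.
\end{equation}
Combine the case $k=0$, the $z$-derivative of the case $k=1$, and the case $k=2$
with $z_1=z_2=z$. The result is
\[
\bE[YT(z)]=\frac2\beta\,\partial_z\bE[T(z)]=0,
\]
because $\bE[T(z)]=0$ by \eqref{e:TD} with $F=1$. Taking $z=-\ri y$ gives
$\bE[Y\overline{Y_y}]=0$ for every $y$. Thus $\bE|Y|^2=0$.

Now \eqref{e:Y} says that the moments of $s(\cdot+a)$ do not depend on $a\in\bR$.
They determine its law, by \eqref{e:S} and Proposition~\ref{p:local}(i). So $\mu$
is stationary. Its intensity is finite by \eqref{e:S}, and equals $1/\pi$ by the
ergodic theorem and Proposition~\ref{p:local}(ii).
\end{proof}

Let $g_j=x_{j+1}-x_j$. We use the Palm inversion formula
\cite[Section 13.3]{DVJ}. For a simple, almost surely nonempty, stationary point
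process on $\bR$ of intensity $1/\pi$, there is a shift-invariant probability
measure $\bQ$ on $(0,\infty)^\bZ$ such that $(g_j)_{j\in\bZ}$ has law
$(g_0/\pi)\,\bQ$. Given the gaps, $x_1$ is uniform on $(0,g_0)$. In particular,
$\bQ$ determines the law of $\mu$ and depends linearly on it.

\begin{proposition}\label{p:ergodic}
The measure $\bQ$ is ergodic under the shift.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:bulk}]
Take two solutions, with gap measures $\bQ_1$ and $\bQ_2$.
Assumption~\ref{a:loop} is linear in the law of $s$, so their equal mixture is a
solution. Its gap measure $(\bQ_1+\bQ_2)/2$ is ergodic by
Proposition~\ref{p:ergodic}. An ergodic measure is extreme among invariant ones,
so $\bQ_1=\bQ_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:ergodic}}

The Pr\'ekopa--Leindler inequality \cite[Theorem 7.1]{Gar} states that if
$f_0,f_1,f_2\ge0$ are integrable on $\bR^n$ and
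$f_0(\frac{u+v}2)^2\ge f_1(u)f_2(v)$ for all $u,v$, then
$(\int f_0)^2\ge\int f_1\int f_2$.

Set $\ell=x_{n+1}$, $\theta_i=x_i/\ell$ and $U(t)=V_n(\ell t)$. By
Corollary~\ref{c:gibbs}, given $\cG_n$, the vector
$\theta=(\theta_1,\dots,\theta_n)$ has a density $\sfp$ proportional to $\sfp_U$
on the simplex $\{0<\theta_1<\dots<\theta_n<1\}$, and $U$ is convex. We write
$\sfp(A)=\int_A\sfp$. By Proposition~\ref{p:local}(ii), almost surely
\begin{equation}\label{e:xi}
x_i=\pi i+\OO(i^{1/4}),\qquad i\ge1.
\end{equation}

\step{Step 1. Typical exteriors and interiors.}
Let $L(t)=\log\frac t{1-t}$, so that $|L|\le L'=\frac1{t(1-t)}$. Define
\[
\cE_n:=\big\{|U'-nL|\le n^{1/3}L'\text{ on }(0,1)\big\}\in\cG_n,\qquad
K_n:=\Big\{\theta:\sum_{i=1}^n\big|L(\theta_i)-L(\tfrac i{n+1})\big|
\le n^{1/3}\Big\}.
\]
We claim that
\begin{equation}\label{e:typical}
\bP\big(\cE_n\cap\{\theta\in K_n\}\big)\to1.
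\end{equation}
Let $w\to u\in(0,\ell)$ in \eqref{e:rep} and \eqref{e:V}. The constant $m=\ri$
and the part of $\rho$ in $(0,\ell)$ together contribute
$\frac1\pi\log\frac u{\ell-u}$. Integrating the rest by parts, we find
\[
V_n'(u)-\frac1\pi\log\frac u{\ell-u}
=\int_{\bR\setminus(0,\ell)}\frac{h(x)\,\rd x}{(x-u)^2}-\frac{h(\ell-)}{\ell-u}
=\OO\Big(\frac{\ell^{1/4}}{\min(u,\ell-u)}\Big),
\]
where we used $h(x)=\OO(\ell^{1/4}+|x-u|^{1/4})$. Since
$\ell=\pi n+\OO(n^{1/4})$, this gives $U'=nL+\OO(n^{1/4})L'$. So almost surely
$\cE_n$ holds for all large $n$.

Next, by \eqref{e:xi}, the counting functions $N(t)=\#\{i\le n:\theta_i\le t\}$
and $N_*(t)=\#\{i\le n:\frac i{n+1}\le t\}$ differ by $\OO(n^{1/4})$. Both
sequences are increasing, so the sum defining $K_n$ equals
$\int_0^1|N-N_*|L'\,\rd t$. This is $\OO(n^{1/4}\log n)$ provided that
$\theta_1=x_1/\ell$ and $1-\theta_n=g_n/\ell$ are at least $n^{-2}$. That holds
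with probability tending to $1$: we have $x_1>0$, the probability
$\bQ(g_n<4/n)=\bQ(g_0<4/n)$ tends to $0$, and the law of the gaps is absolutely
continuous with respect to $\bQ$. This proves \eqref{e:typical}.

\step{Step 2. The exterior has a subextensive effect.}
Let $\sfp,\tilde\sfp$ come from two potentials $U,\tilde U$ that satisfy the bound
in $\cE_n$. Then $|U'-\tilde U'|\le2n^{1/3}L'$. So on $K_n$, the sum
$\sum_i(U-\tilde U)(\theta_i)$ is within $2n^{2/3}$ of its value at
$\theta_i=\frac i{n+1}$. Hence $\sfp/\tilde\sfp$ varies on $K_n$ by a factor of at
most $e^{4\beta n^{2/3}}$, and
\begin{equation}\label{e:compare}
\sfp(B)\,\tilde\sfp(A)\ge e^{-4\beta n^{2/3}}\,\sfp(A)\,\tilde\sfp(B),
\qquad A,B\subset K_n.
\end{equation}

\step{Step 3. Concentration.}
Fix a bounded Lipschitz function $f$ on $\bR^k$, and let
\[
f_n(\theta):=\frac1n\sum_{i=1}^{n-k}
f\Big(\log\big(\pi n(\theta_{i+1}-\theta_i)\big),\dots,
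\log\big(\pi n(\theta_{i+k}-\theta_{i+k-1})\big)\Big).
\]
For $a<b$, put $A=K_n\cap\{f_n<a\}$ and $B=K_n\cap\{f_n>b\}$. Take $\theta\in A$
and $\theta'\in B$, and set
$r_i=\log\frac{\theta_{i+1}-\theta_i}{\theta'_{i+1}-\theta'_i}$. By the
Cauchy--Schwarz inequality and $\min(1,r^2)\le C\log\cosh(r/2)$,
\[
(b-a)^2\le\Big(\frac Cn\sum_{i<n}\min(1,|r_i|)\Big)^2
\le\frac Cn\sum_{i<n}\log\cosh\frac{r_i}2.
\]
Every factor of $\sfp_U$ is log-concave. For the nearest-neighbor factors we use
the exact ratio $\cosh(r_i/2)$ of the arithmetic mean to the geometric mean of
the two gaps. This gives
\[
\sfp\Big(\frac{\theta+\theta'}2\Big)^2
\ge\sfp(\theta)\sfp(\theta')\prod_{i<n}\Big(\cosh\frac{r_i}2\Big)^{2\beta}
\ge e^{\gamma n}\sfp(\theta)\sfp(\theta'),
\]
where $\gamma>0$ depends only on $\beta,f,a,b$. The Pr\'ekopa--Leindler
inequality for $e^{-\gamma n/2}\sfp$, $\sfp\mathbf 1_A$ and $\sfp\mathbf 1_B$
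yields
\begin{equation}\label{e:conc}
\sfp(A)\,\sfp(B)\le e^{-\gamma n}.
\end{equation}

\step{Step 4. Conclusion.}
By Birkhoff's theorem, $\frac1n\sum_{i=1}^nf(\log g_i,\dots,\log g_{i+k-1})$
converges $\bQ$-almost surely to a limit $\bar f$. The law of the gaps is
equivalent to $\bQ$ and $\pi n/\ell\to1$, so $f_n(\theta)\to\bar f$ almost surely
under $\bP$. Suppose that $\bar f$ is not almost surely constant. Then there are
$a<b$ and $\delta>0$ with $\bP(\bar f<a)>\delta$ and $\bP(\bar f>b)>\delta$. By
\eqref{e:typical}, for all large $n$,
\[
\bE[\mathbf 1_{\cE_n}\sfp(A)]>\delta,\qquad\bE[\mathbf 1_{\cE_n}\sfp(B)]>\delta.
\]
So there are two exteriors in $\cE_n$ whose conditional densities satisfy
$\sfp(A)>\delta$ and $\tilde\sfp(B)>\delta$. By \eqref{e:compare} and
\eqref{e:conc},
\[
\delta^3e^{-4\beta n^{2/3}}\le\sfp(A)\,\sfp(B)\le e^{-\gamma n},
\]
which is false for large $n$. Thus $\bar f$ is constant for every $k$ and $f$.
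The functions $f(\log g_1,\dots,\log g_k)$ and their shifts are dense in
$L^2(\bQ)$, so $\bQ$ is ergodic. \qed

\subsection{Proof of Theorem~\ref{t:edge}}

The Holley--Preston inequality \cite{Pre}, \cite[Theorem 2.2]{KR} states that if
two probability densities on $\bR^n$ satisfy
\begin{equation}\label{e:holley}
\sfp(u)\,\tilde\sfp(v)\le\sfp(u\wedge v)\,\tilde\sfp(u\vee v)
\qquad\text{for all }u,v\in\bR^n,
\end{equation}
then $\int\Phi\,\sfp\le\int\Phi\,\tilde\sfp$ for every bounded measurable
increasing $\Phi$. Here $\wedge$, $\vee$ and the order are coordinatewise.

Let $(x_j)$ and $(y_j)$ be the particles of two independent solutions, with
potentials $V_n$ and $\tilde V_n$. By Proposition~\ref{p:local}(ii),
$j=\frac2{3\pi}|x_j|^{3/2}+\OO(|x_j|^{1/4})$ as $j\to\infty$, and likewise for
$y_j$. Hence almost surely
\begin{equation}\label{e:rigid}
x_j=-(3\pi j/2)^{2/3}+\OO(j^{-1/6}),\qquad y_j=-(3\pi j/2)^{2/3}+\OO(j^{-1/6}).
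\end{equation}
Fix $\eps>0$. The event $G_n=\{x_j\le y_j+\eps\text{ for all }j>n\}$ therefore
has probability tending to $1$. Condition on $(x_j,y_j)_{j>n}$, and suppose that
$G_n$ holds. By Corollary~\ref{c:gibbs}, the conditional densities $\sfp$ of
$(x_i)_{i\le n}$ and $\tilde\sfp$ of $(y_i+\eps)_{i\le n}$ have the form
\eqref{e:density}. Their potentials are $V_n$ and $\tilde V_n(\cdot-\eps)$, and
they live on decreasing vectors with last entry larger than $x_{n+1}$ and
$y_{n+1}+\eps$, respectively.

\step{Step 1. The forces are ordered.}
Subtract the two representations \eqref{e:rep}. The numbers of $x$-particles and
$y$-particles in $(-R,R]$ differ by $\OO(R^{1/4})$, and by \eqref{e:rigid} each
unmatched term is $\OO(1/R)$. Thus, for $t>y_{n+1}+\eps$,
\[
V_n'(t)-\tilde V_n'(t)=\sum_{j>n}\Big(\frac1{x_j-t}-\frac1{y_j-t}\Big).
\]
Integrating $\tilde V_n''(u)=\sum_{j>n}(y_j-u)^{-2}$ over $[t-\eps,t]$ and
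adding, we get
\begin{equation}\label{e:force}
V_n'(t)-\tilde V_n'(t-\eps)
=\sum_{j>n}\Big(\frac1{t-y_j-\eps}-\frac1{t-x_j}\Big)\ge0.
\end{equation}

\step{Step 2. Verification of \eqref{e:holley}.}
We may assume $\sfp(u)\tilde\sfp(v)>0$. Then $u\wedge v$ and $u\vee v$ are
strictly decreasing, and they lie in the domains of $\sfp$ and $\tilde\sfp$
because $x_{n+1}\le y_{n+1}+\eps$. We compare the two sides factor by factor. The
$i$-th one-body factors are equal if $u_i\le v_i$. If $u_i>v_i$, the required
inequality says that $V_n-\tilde V_n(\cdot-\eps)$ is at least as large at $u_i$
as at $v_i$, which follows from \eqref{e:force}. The factors for a pair $i<j$ are
equal unless $u_i-v_i$ and $u_j-v_j$ have opposite signs. In that case the
required inequality is
\[
(v_i-u_j)(u_i-v_j)-(u_i-u_j)(v_i-v_j)=(u_i-v_i)(v_j-u_j)\ge0.
\]

\step{Step 3. Conclusion.}
Let $\Phi$ be bounded, continuous and increasing on $\bR^k$. For $n\ge k$, the
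Holley--Preston inequality on $G_n$ gives
\[
\bE\,\Phi(x_1,\dots,x_k)\le\bE\,\Phi(y_1+\eps,\dots,y_k+\eps)
+2\|\Phi\|_\infty\big(1-\bP(G_n)\big).
\]
Let $n\to\infty$ and then $\eps\to0$. Exchanging the two solutions gives the
reverse inequality. Such functions $\Phi$ determine a law on $\bR^k$, so $(x_j)$
and $(y_j)$ have the same law. \qed

\end{document}
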